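\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diff}{\,\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Av}{Av}

\title{Local Universality of Young Tableaux of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

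\begin{document}

\begin{abstract}
We prove that a large random standard Young tableau of arbitrary shape has a universal local limit around every prescribed box of the liquid region. The limit is a random tableau on $\Z^2$ which remembers the shape only through a slope. For uniform tableaux it is the bulk limit of the interlacing eigenvalues of successive minors of a random matrix; in particular, the gap between two diagonally adjacent entries follows the Gaudin--Mehta law. Universality holds for every value of the Jack parameter, and its proof uses no determinantal formulas. We derive it from a relaxation theorem for Kerov's growth process: started from deterministic data, the process reaches local equilibrium once the number of added layers diverges, however slowly.
\end{abstract}

\maketitle

\section{Introduction}

Young diagrams and random matrices are both described by interlacing sequences. If $a_k$ and $b_k$ are the positions of the addable and the removable corners of a diagram $\lambda$, then
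\begin{equation}\label{eq:F}
F_\lambda(z)=\frac{\prod_k(z-a_k)}{\prod_k(z-b_k)}=z-\sum_k\frac{\nu_k}{z-b_k}
\end{equation}
has the same form as the ratio $\det(z-H)/\det(z-\widehat H)$ for a Hermitian matrix $H$ and its minor $\widehat H$. Kerov made this correspondence the basis of an asymptotic theory \cite{Ker93}, and Biane showed that restricting a representation of the symmetric group has the same macroscopic effect as passing to a minor of a randomly rotated matrix \cite{Bia}. Erd\H{o}s and Schr\"oder \cite{ES} examined how far the analogy reaches in the bulk. They computed the fluctuations of the diagram built from a Wigner matrix and its minor, and found that they differ from those of a Plancherel diagram. In this paper we turn to the microscopic scale and to the whole chain of interlacing sequences. There the analogy becomes exact, whatever the diagram.

The chain in question is a \emph{standard tableau}, that is, a filling $\mathsf T$ of a diagram $\lambda$ with the numbers $1,\dots,n$ which increases along rows and columns. The entries on neighbouring diagonals interlace, as do the eigenvalues of consecutive minors. A uniform tableau can be sampled by removing boxes one at a time, with probabilities proportional to the residues $\nu_k$ in \eqref{eq:F}. If the boxes are drawn as rectangles of aspect ratio $\theta>0$, the same rule produces the Jack deformation of the uniform measure \cite{Ker00}, in which $2\theta$ plays the role of Dyson's index $\beta$. Our main result says that, for any sequence of diagrams with a limit shape and around any prescribed box $x_n$ in the liquid region,
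\begin{equation}\label{eq:informal}
\mathsf T(x_n+x)\approx \mathsf T(x_n)+\delta_n\,\cT_{\theta,p}(x),\qquad x\in\Z^2 .
\end{equation}
Here $\delta_n$ is an explicit scale of order $\sqrt n$, and $\cT_{\theta,p}$ is a random array whose law depends only on $\theta$ and on a local slope $p\in(0,1)$. In Appendix \ref{sec:minors} we identify $\cT_{1,p}$ with the bulk limit of the eigenvalues of successive minors.

For uniform tableaux the macroscopic picture is well understood \cite{Bia,PR,Sun}. Local limits have been obtained from a determinantal formula of Gorin and Rahman, who applied it to the staircase \cite{GR}. The work closest to ours is that of Borga, Boutillier, F\'eray and M\'eliot \cite{BBFM}. For dilations of a fixed diagram they proved convergence to Boutillier's bead process \cite{Bou}, which also describes the minors of complex Wigner matrices \cite{HuaMinors}; see \cite{FFN} for an earlier finite model. In the same determinantal class, Gorin and Petrov proved local universality for noncolliding walks with general initial data \cite{GP}, and Aggarwal used their result to treat lozenge tilings of general domains \cite{Agg}. For general $\theta$ there are global limit theorems \cite{DF,HuaWalks} and results at the edge \cite{GH,Xu}, but we know of no two-dimensional local limit in the bulk, for any shape. To our knowledge \eqref{eq:informal} is new for $\theta=1$ as well, because the shape is arbitrary and because the box is fixed. Fixing a box corresponds to fixing the label of an eigenvalue, a problem studied for GUE minors in \cite{Tao}.

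We deduce \eqref{eq:informal} from a theorem about Kerov's growth process. This process also contains the $\beta$-nonintersecting Poisson walks of \cite{GS,HuaWalks}, and our theorem is a discrete counterpart of the fast local relaxation of Dyson Brownian motion \cite{LSY}. The continuous methods do not transfer directly. The difference of two coupled discrete processes is integer valued and solves no parabolic equation, and the characterizations of the $\mathrm{Sine}_\beta$ process in \cite{BH,Ass} concern a single level of a continuous gas.

Our proof has three steps. First we establish rigidity by following random characteristics, a method from \cite{HL,vSW}; see also \cite{HuaWalks}. Second, we show that two interfaces at distance at most one have nearly the same law in the distant future. To this end we accelerate the lower interface wherever it lags behind. When the acceleration is spread over many dyadic scales, it removes the discrepancy at a vanishing cost in entropy. This adapts the time-shift argument of Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV}, and it shows that every local limit is translation invariant. Third, we run two local limits with the same noise and show, in the spirit of Liggett \cite{Lig} and Rezakhanlou \cite{Rez}, that they almost never cross. Locally they are then at distance at most one, and the second step applies again. The argument gives neither a rate of convergence nor a formula for the limit when $\theta\neq1$, and it does not cover skew shapes with both boundaries prescribed.

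\section{Main Results}

Fix $\theta>0$. The \emph{box} $x=(i,j)\in\Z^2$ is the square $[i-1,i]\times[j-1,j]$. It lies in row $i$, in column $j$ and on diagonal $j-i$. The \emph{content} of a point $(i,j)\in\R^2$ is $c=j-\theta i$. A \emph{path} is a function $h\colon\Z\to\Z$ with $h_k-h_{k+1}\in\{0,1\}$. We draw it as the staircase through the vertices $(h_k,h_k+k)$, whose contents are $c_k=k+(1-\theta)h_k$, and we say that it \emph{covers} the box $(i,j)$ if $h_{j-i}\ge i$. We call $k$ a \emph{corner} if a box can be added on diagonal $k$, that is, if $h_{k-1}-1=h_k=h_{k+1}$.

The content increases along a path. Let $J(c)$ be the column coordinate of its point of content $c$, so that $J'=1$ on horizontal edges and $J'=0$ on vertical ones. A \emph{Kerov function} of the path is any function
\begin{equation}\label{eq:m}
m(z)=a\exp\int_\R\Big(\frac1{c-z}-\frac{c}{1+c^2}\Big)J'(c)\diff c,\qquad a>0 .
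\end{equation}
It extends from the upper half plane $\C_+$ to a meromorphic function whose poles are the contents of the corners. Since $0\le\arg m\le\pi$ in $\C_+$, we have
\begin{equation}\label{eq:herglotz}
\Im m(z)=B\eta+\sum_k\frac{\mu_k\,\eta}{|c_k-z|^2},\qquad \eta=\Im z,
\end{equation}
where $B\ge0$, and $\mu_k$ is positive at corners and zero elsewhere. When a set $\mathcal A$ of boxes is added to the path, we replace $m$ by
\begin{equation}\label{eq:update}
m(z)\exp\Big(\theta\iint_{\mathcal A}\frac{\diff i\diff j}{(c-z)^2}\Big).
\end{equation}
An integration by parts shows that this is a Kerov function of the new path.

\emph{Kerov's growth process} adds a box at the corner $k$ with rate $\mu_k$. We write $T(x)$ for the time at which the box $x$ is added. If there are finitely many corners, then $B$ is conserved and the total rate drops by $\theta B$ at each step, so the process does not explode. Finally, for $0<p<1$ we set
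\begin{equation}\label{eq:zeta}
\ell=1-p+\theta p,\qquad \rho=\frac{1-p}{\ell},\qquad \zeta_p=\frac\pi\ell\,(\cot\pi\rho+\ii).
\end{equation}
Every point of $\C_+$ can be written uniquely as $v\zeta_p$ with $v>0$.

\begin{theorem}\label{thm:main}
For every $\theta>0$ and $0<p<1$ there is a random array $\cT_{\theta,p}\colon\Z^2\to\R$ with the following property. Let $R=R_n\to\infty$, and start the growth process from deterministic paths with finitely many corners whose Kerov functions satisfy
\[
m^{(n)}(Rz)\to\fm(z)\quad(z\in\C_+),\qquad RB^{(n)}\to b,
\]
where $\fm$ is not an affine function with real coefficients. Given $w\in\C_+$, define $t>0$, $E\in\R$, $v>0$ and $p$ by
\begin{equation}\label{eq:liquid}
E=w-\theta\,\fm(w)\int_0^te^{-\theta bu}\diff u,\qquad e^{-\theta bt}\,\fm(w)=v\zeta_p .
\end{equation}
Let $x_n$ be deterministic boxes of content $(E+o(1))R$ whose distance from the path at time $tR$ is $o(R)$ in probability. Then
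\[
\big(v\,[T(x_n+x)-T(x_n)]\big)_{x\in\Z^2}\Rightarrow\cT_{\theta,p}
\]
in the sense of finite dimensional distributions.

The array $\cT_{\theta,p}$ increases along rows and columns, has almost surely distinct entries and has stationary increments. Moreover, $\E\,\cT_{\theta,p}(i,j)=(1-p)i+pj$, and $-\cT_{\theta,p}(-\,\cdot\,)$ has the same law as $\cT_{\theta,p}$.
\end{theorem}

\begin{remark}
Boxes $x_n$ as in the theorem always exist, by Lemma \ref{lem:lln}. The number of layers added before $x_n$ is of order $R$ and may diverge arbitrarily slowly. Nothing is assumed about the initial path on scales below $R$.

Two examples are worth recording. For the boundary of a Young diagram and $m=-R/F_\lambda$, the process is the Jack--Plancherel growth process started from $\lambda$, see \cite{Ker00}. For a path whose vertical edges have contents $(y_i,y_i+\theta)$, $1\le i\le N$, we may take $m=-\prod_i(z-y_i)/(z-y_i-\theta)$. Then $y_i$ jumps by one with rate $\theta\prod_{j\ne i}(1+\theta/(y_i-y_j))$, and we obtain the nonintersecting walks of \cite{GS,HuaWalks}.
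\end{remark}

We now specialize to tableaux. In \eqref{eq:F} let $a_k$ and $b_k$ be the contents of the vertices at which the boundary of $\lambda$ turns. Then $\nu_k>0$ and $\sum_k\nu_k=\theta|\lambda|$. The \emph{$\theta$-random tableau} of shape $\lambda$ is obtained by choosing the removable box at $b_k$ with probability $\nu_k/(\theta|\lambda|)$, writing $|\lambda|$ into it, and repeating this with the remaining diagram. By \cite{Ker00}, it is the order in which the Jack--Plancherel growth process adds its boxes, given that it leads from the empty diagram to $\lambda$. For $\theta=1$ it is uniformly distributed.

\begin{theorem}\label{thm:tableau}
Let $\mathsf T$ be the $\theta$-random tableau of a shape $\lambda_n$ with $n$ boxes, and put $R=\sqrt{\theta n}$. Assume that $F_{\lambda_n}(Rz)/R\to F(z)\not\equiv z$ on $\C_+$. Given $w\in\C_+$, set
\[
q=1-\frac{\Im w}{\Im F(w)},\quad E=w-(1-q)F(w),\quad \varphi=\frac{\arg F(w)}{\pi},\quad p=\frac{\varphi}{\varphi+\theta(1-\varphi)},\quad \delta_n=\frac{\pi R}{\ell\,\Im F(w)} .
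\]
The boundary of the diagram formed by the entries up to $qn$, rescaled by $1/R$, converges in probability to a deterministic curve. If $x_n$ are deterministic boxes and $x_n/R$ tends to the point of content $E$ on this curve, then
\[
\Big(\frac{\mathsf T(x_n+x)-\mathsf T(x_n)}{\delta_n}\Big)_{x\in\Z^2}\Rightarrow\cT_{\theta,p}.
\]
In particular, the relative order of the entries in any fixed window around $x_n$ has a universal limit law.
\end{theorem}

The hypothesis only says that $\lambda_n/R$ has a nonempty limit shape, and $n$ may run through a subsequence. The points obtained as $w$ ranges over $\C_+$ form the \emph{liquid region}. It has full measure in the limit shape, see Remark \ref{rem:full}.

\section{Construction of Local Limits}\label{sec:existence}

We fix $p$ and write $\zeta=\zeta_p$. The letters $C$ and $\kappa$ denote large and small positive constants that depend on $\theta$ and $p$; further dependence is shown by subscripts. Let $\cH$ be the set of paths with $\sum_k|h_k+pk|/(1+k^2)<\infty$, with the distance $\sum_k|h_k-g_k|/(1+k^2)$. In view of the identity
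\begin{equation}\label{eq:Jh}
J(c_k)-\rho c_k=\frac\theta\ell\,(h_k+pk),
\end{equation}
each $h\in\cH$ has the Kerov function
\begin{equation}\label{eq:mh}
m_h(z)=\zeta\exp\int_\R\frac{J(c)-\rho c}{(c-z)^2}\diff c ,
\end{equation}
which is the only one that tends to $\zeta$ at $\ii\infty$. Paths in $\cH$ always carry this function. Constants do not contribute to the integral, so the rates $\mu_k(h)$ commute with translations of $\Z^2$. In particular $\mu_k(h+1)=\mu_k(h)$. The growth process on $\cH$ is constructed in Lemma \ref{lem:dynamics}.

\begin{definition}[Local Limit]\label{def:limit}
Let $T\colon\Z^2\to\R$ be a random array with $T(0)=0$, and let $h(t)$ be the path covering $\{x:T(x)\le t\}$. We call $T$, or $h$, a \emph{local limit} if the following holds for every box $x$.
\begin{itemize}
\item[(M)] The process $(h(T(x)+t))_{t\ge0}$ is the growth process on $\cH$ started from $h(T(x))$.
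\item[(R)] There is a random variable $\Xi_x\ge1$, with all moments bounded uniformly in $x$, such that
\[
\big|h_{k+l}(T(x)+s)-h_k(T(x))+pl-s\big|\le\Xi_x\,(1+|l|+|s|)^{1/10}\qquad(l\in\Z,\ s\in\R),
\]
where $k$ is the diagonal of $x$.
\end{itemize}
\end{definition}

The proof of Theorem \ref{thm:main} splits into two parts.

\begin{proposition}[Existence]\label{prop:existence}
The arrays in Theorem \ref{thm:main} are tight, and each of their limit points is a local limit.
\end{proposition}

\begin{proposition}[Uniqueness]\label{prop:uniqueness}
For given $\theta$ and $p$, all local limits have the same law, and this law has stationary increments.
\end{proposition}

Together they give the convergence in Theorem \ref{thm:main}. The entries of the limit are distinct by (M), and their means are determined by stationarity and (R). The symmetry is proved in Section \ref{sec:tableaux}. The present section contains the proof of Proposition \ref{prop:existence}.

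\subsection{Comparison of Paths}

The representation \eqref{eq:herglotz} gives
\begin{equation}\label{eq:lip}
|m'|\le\frac{\Im m}{\eta},\qquad|m''|\le\frac{2\Im m}{\eta^2},\qquad|(\log m)'|\le\frac1\eta .
\end{equation}
Consider two paths $g\le h$ whose Kerov functions $m_g,m_h$ are related by \eqref{eq:update}, with $\mathcal A$ the region between them. In $\cH$ this relation is automatic. If $k$ is a corner of $g$ and $h_k=g_k$, then $h$ has the same corner. Evaluating \eqref{eq:update} at $z=c_k$, we find that whenever $h_k=g_k$,
\begin{equation}\label{eq:mono}
\mu_k(h)\ge\mu_k(g),\qquad\text{and}\qquad\mu_k(h)\ge e^{\kappa/(k-l)^2}\mu_k(g)\quad\text{if }h_l>g_l .
\end{equation}
We measure the region between the paths by the nonnegative harmonic function
\[
U(z)=U_{g,h}(z)=\iint_{\mathcal A}\Im\frac1{c-z}\diff i\diff j=\frac1\theta\int_\R(J_h-J_g)(c)\,\Im\frac1{c-z}\diff c .
\]
With $f=\log(m_h/m_g)$ we have
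\begin{equation}\label{eq:Uf}
|f|\le\frac{\theta U}{\eta},\qquad|f'|\le\frac{2\theta U}{\eta^2},\qquad\frac{\mathrm d}{\mathrm ds}U(z+\theta\zeta s)\Big|_{s=0}=\Im\big[\zeta f(z)\big].
\end{equation}
For a given path let $P_k(z)$ be the integral of $\Im(c-z)^{-1}$ over the first uncovered box on diagonal $k$. Write $\langle u\rangle(z)=\int_0^1\int_0^1u(z-a+\theta a')\diff a\diff a'$. Then \eqref{eq:herglotz} yields
\begin{equation}\label{eq:flux}
\sum_k\mu_kP_k(z)=\langle\Im m\rangle(z)-B\eta .
\end{equation}
Hence, if both paths grow and remain ordered, the drift of $U(z)$ is $\langle\Im(m_h-m_g)\rangle(z)$. By \eqref{eq:lip} and \eqref{eq:Uf},
\begin{equation}\label{eq:crude}
\big|\langle\Im(m_h-m_g)\rangle(z)\big|\le C\,|m_h(z)|\,\frac{U(z)}{\eta}\qquad\text{if }\eta\ge1\text{ and }U(z)\le C\eta .
\end{equation}

\subsection{Infinite Dynamics}

Let $\mathcal N$ be a Poisson process of unit intensity on $\Z\times\R_+\times\R_+$. We drive all processes by the following \emph{rule}: at a point $(k,t,u)\in\mathcal N$, a box is added on diagonal $k$ if $u<\mu_k(h(t-))$. Let $h^L(t)$ be the finite Markov chain that uses only the points with $|k|\le L$. By \eqref{eq:mono} it is increasing in $L$ and in the initial path.

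\begin{lemma}\label{lem:dynamics}
\emph{(i)} For $h\in\cH$, the chains $h^L$ increase to an $\cH$-valued strong Markov process which obeys the rule, preserves order and eventually covers every box.

\emph{(ii)} Suppose that each $h^{(n)}$ has finitely many corners or lies in $\cH$, that $h^{(n)}\to h\in\cH$ pointwise, and that $m^{(n)}(\ii)\to m_h(\ii)$. Then any box not covered by $h$ is added at the same time by the processes started from $h^{(n)}$ and from $h$, with probability tending to one.
\end{lemma}

\begin{proof}
Consider any initial path with $h_0=0$ and $|m(\ii y)|\le2|\zeta|$ for $y\in\{\eta,L\}$, where $\eta$ and $L/\eta$ are large. Let $L'\ge L$, and let $\sigma$ be the first time at which $U_{h(0),h^{L'}(t)}(\ii y)>\kappa y$ for one of these two values of $y$. Before $\sigma$, every path between $h(0)$ and $h^{L'}(t)$ has $|m(\ii y)|\le C$ by \eqref{eq:Uf}. Thus \eqref{eq:flux} gives $\P(\sigma\le t)\le Ct/\eta$. If $\kappa$ is small, we also have $h_0^{L'}\le\eta$ before $\sigma$, because the added region contains the square $[0,h_0^{L'}]^2$. Hence $|c_k|\ge L/C$ for $|k|>L$.

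By \eqref{eq:flux} and \eqref{eq:crude}, the drift of $V=U_{h^L,h^{L'}}(\ii\eta)$ before $\sigma$ is at most
\[
\frac{CV}{\eta}+\sum_{|k|>L}\mu_k(h^L)P_k(\ii\eta)\le\frac{CV}\eta+\frac{C\eta}{L}\Im m_{h^L}(\ii L)\le\frac{CV}{\eta}+\frac{C\eta}L .
\]
A fixed box $x$ between the two paths forces $V\ge\kappa_{x,\eta}$. Gronwall's inequality and optional stopping therefore give, uniformly in $L'$,
\begin{equation}\label{eq:trunc}
\P\big(x\text{ lies between }h^L(s)\text{ and }h^{L'}(s)\text{ for some }s\le t\big)\le\frac{Ct}\eta+\frac{C_{x,t,\eta}}L .
\end{equation}

If $h\in\cH$, then $\eta$ may be arbitrarily large, and the bound on $\sigma$ shows that $h(t)=\lim h^L(t)$ lies in $\cH$. The paths between $h(0)$ and $h(t)$ form a compact subset of $\cH$, on which $\mu_k$ is continuous. So the limit obeys the rule. Any $\cH$-valued process obeying the rule dominates every $h^L$, so the limit is the smallest such process. This property survives restarting at a stopping time, which gives the strong Markov property. By \eqref{eq:mono}, the rate of a corner cannot decrease before its box is added. Each box is preceded by only finitely many uncovered ones, so it is eventually added. This proves (i).

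In (ii), the chains with fixed $L$ have the same finite state space for large $n$, and their rates converge by \eqref{eq:m}. They therefore coincide up to any fixed time with probability tending to one. Now apply \eqref{eq:trunc} with $L'\to\infty$ to both processes, and let $L$ and then $\eta$ tend to infinity.
\end{proof}

\subsection{Rigidity}

In this subsection the initial path has finitely many corners. We denote by $m_t$ and $J_t$ the Kerov function and the column function at time $t$, and we put $s(t)=\theta\int_0^te^{-\theta Bu}\diff u$.

\begin{lemma}\label{lem:char}
Fix $\delta,D,L>0$ and a compact set $\mathcal K\subset\C_+$. For large $R$, uniformly in the initial data, the following holds with probability at least $1-R^{-D}$.
\begin{itemize}
\item[(i)] Whenever $w\in R\mathcal K$, $m_0(w)\in\mathcal K$, $t\le LR$ and $z=w-s(t)m_0(w)$ has imaginary part $\eta\ge R^\delta$,
\[
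|\log m_t(z)+\theta Bt-\log m_0(w)|\le R^\delta/\eta .
\]
\item[(ii)] For all intervals $I\subset[-LR,LR]$ and $I'\subset[0,LR]$ with integer endpoints, the number of boxes added during $I'$ at corners with content in $I$ differs from its compensator $V$ by at most $R^\delta(1+\sqrt V)$, provided $V\le R^3$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Bernstein's inequality for martingales \cite{vdG}: if the jumps of a real martingale are bounded by $a$, then the probability that it moves by $y$ while its predictable variation is at most $V$ is bounded by $2\exp[-y^2/(2V+2ay)]$. A union bound over the intervals and over dyadic $V$ gives (ii).

For (i) note that $B\le\Im m_0(w)/\Im w=\cO(1/R)$. Let $z_t$ solve $\dot z_t=-\theta m_t(z_t)$ with $z_0=w$, put $\eta_t=\Im z_t$, and consider $X_t=\log m_t(z_t)+\theta Bt$ as long as $\eta_t\ge R^\delta/2$. By \eqref{eq:update}, the drift of $\log m_t(z)$ at a fixed $z$ is $\theta(\langle m_t'\rangle(z)-B)$. So the drift of $X$ is
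\[
\theta\big(\langle m_t'\rangle-m_t'\big)(z_t)=\cO\big(\eta_t^{-2}\Im m_t(z_t)\big).
\]
The jumps of $X$ are $\cO(\eta_t^{-2})$, and its predictable variation grows at a rate of at most
\[
C\sum_k\mu_k|c_k-z_t|^{-4}\le C\eta_t^{-3}\Im m_t(z_t).
\]
Since $\dot\eta_t=-\theta\Im m_t(z_t)$, the drift accumulated down to height $\eta$ is $\cO(\eta^{-1})$, and the accumulated variation is $\cO(\eta^{-2})$. Apply Bernstein's inequality for dyadic $\eta$, and for $w$ in a net of mesh one among the admissible points. With the required probability, $|X_t-X_0|\le R^{\delta/2}/\eta_t$ throughout.

On this event $m_t(z_t)$ stays in a compact subset of $\C_+$, so $\eta_t$ decreases at a rate bounded below. Integrating the equation for $z_t$, we obtain
\[
z_t=w-s(t)m_0(w)+\cO(R^{\delta/2}\log R).
\]
The last bound in \eqref{eq:lip} now transfers the estimate from $z_t$ to $z$, and from the net to all $w$.
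\end{proof}

From now on $\epsilon=1/30$ and $\delta=\epsilon/5$, and $\zeta'$ lies in a small fixed neighbourhood of $\zeta$. We call the process \emph{flat at scale $r$ around $(E,t)$ with value $\zeta'$} if for all $|u-t|\le r$ and $|c-E|\le r$,
\begin{gather}
|\log m_u(c+\ii\eta)-\log\zeta'|\le r^\epsilon/\eta\qquad(r^\epsilon\le\eta\le r),\label{eq:flat1}\\
\Big|J_u(c)-J_t(E)-\frac{\arg\zeta'}\pi(c-E)-\frac{\theta\Im\zeta'}{\pi}(u-t)\Big|\le r^{2\epsilon}\qquad(|u-t|\le r-1).\label{eq:flat2}
\end{gather}

\begin{lemma}\label{lem:flat}
Let $r$ be large with $R^{1/4}\le r\le R^{1/2}$, and suppose that the above window lies in the range of Lemma \ref{lem:char}\emph{(ii)}. On the event of that lemma, \eqref{eq:flat1} implies \eqref{eq:flat2}.
\end{lemma}

\begin{proof}
Pleijel's formula \cite{Ple} states that an analytic function $G$ on $\C_+$ with $\Im G\ge0$ and representing measure $\nu$ satisfies
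\[
\pi\nu([a,a'])=\Im\int_\Gamma G(z)\diff z+\cO\big(\eta_0|G(a+\ii\eta_0)|+\eta_0|G(a'+\ii\eta_0)|\big)
\]
for any contour $\Gamma\subset\C_+$ from $a+\ii\eta_0$ to $a'+\ii\eta_0$. Take $\eta_0=r^\epsilon$, and let $\Gamma$ consist of three sides of a rectangle reaching height $r$. Applied to $G=\log m_u$ and to $G=m_u$, the formula gives, for $[a,a']\subset[E-r,E+r]$,
\[
J_u(a')-J_u(a)=\frac{\arg\zeta'}\pi(a'-a)+\cO(r^\epsilon\log r),\qquad\sum_{a\le c_k\le a'}\mu_k=\frac{\Im\zeta'}\pi(a'-a)+\cO(r^\epsilon\log r).
\]
For integer times $u<u'$ in the window, the first estimate shows that $J_{u'}-J_u$ equals a constant $Y\ge0$ up to $\cO(r^\epsilon\log r)$. Take an interval $I$ in the window with integer endpoints and length at least $r$. Comparing areas, we see that the number of boxes added over $I$ between $u$ and $u'$ is $|I|Y/\theta+\cO(Y+r^{1+\epsilon}\log r)$. By the second estimate and Lemma \ref{lem:char}(ii), the same number is $|I|(u'-u)\Im\zeta'/\pi+\cO(r^{1+\epsilon}\log r)$. This determines $Y$ up to $\cO(r^\epsilon\log r)$. The remaining times follow by monotonicity.
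\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
Dividing the Kerov functions by $v$ rescales time, so we may assume $v=1$.

\emph{The largest scales.} The representing measure of $\fm$ is nonzero, and $\Re(c-w)^{-2}<|c-w|^{-2}$ for real $c$. Hence both $b$ and $\Re\fm'(w)$ are smaller than $\Im\fm(w)/\Im w$. The first inequality shows that \eqref{eq:liquid} determines $t$. The second shows that the right hand side of the first equation in \eqref{eq:liquid}, at fixed $t$, has a nonzero derivative in $w$.

Consequently, for large $n$ and for $(z,u)/R$ in a fixed neighbourhood of $(E,t)$, the equation $z=w'-s(u)m_0(w')$ has a solution $w'(z,u)$ near $Rw$ which is Lipschitz uniformly in $n$. The function $M(z,u)=e^{-\theta Bu}m_0(w'(z,u))$ has Lipschitz constant $\cO(1/R)$, and $M(ER,tR)\to\zeta$. By Lemmas \ref{lem:char} and \ref{lem:flat}, with probability tending to one the process is flat at every scale $r\in[R^{1/4},R^{1/2}]$ around every real point $(c,u)$ of a smaller such neighbourhood, with value $M(c,u)$. By \eqref{eq:flat2} the path advances there at a speed bounded below. Therefore $T(x_n)=(t+o(1))R$ in probability.

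We move the origin to the box $x_n$ and the time $T(x_n)$. We have shown flatness around $(0,0)$ at the scales $[R^{1/4},R^{1/2}]$, with one random value $\zeta_n$ that tends to $\zeta$ in probability.

\emph{Smaller scales.} Let $r\le R^{1/4}$ be large. Let $\sigma$ be the first time at which $h_0\ge-\alpha r^2$, where $\alpha$ is a small constant depending on $\theta$ and $p$. In the original clock this is a stopping time. Apply Lemma \ref{lem:char} to the process restarted at $\sigma$, with $r^2$ in place of $R$. We claim that on the resulting event, flatness around $(0,0)$ at scale $r^2$ implies flatness at scale $r$ with the same value $\zeta_n$.

Indeed, \eqref{eq:flat2} and \eqref{eq:Jh} give $\alpha r^2/2\le-\sigma\le2\alpha r^2$. The disc with centre $\theta|\sigma|\zeta_n$ and radius $\theta|\sigma|\Im\zeta_n/2$ then lies in the range of \eqref{eq:flat1} at scale $r^2$, so $m_\sigma=\zeta_n+\cO(r^{2\epsilon-2})$ on this disc. Moreover $B=\cO(r^{-4})$. For $|z|,|u|\le2r$, Rouch\'e's theorem provides a point $w'$ in the disc with $z=w'-s(u-\sigma)m_\sigma(w')$. For $r^\epsilon\le\eta\le r$, Lemma \ref{lem:char}(i) now gives
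\[
|\log m_u(z)-\log\zeta_n|\le r^{2\delta}/\eta+Cr^{2\epsilon-2}+CBr^2\le r^\epsilon/\eta ,
\]
where we used that $Br^3=\cO(R^{-1/4})$. Lemma \ref{lem:flat} completes the proof of the claim.

We apply the claim along $r,r^2,r^4,\dots$ and use \eqref{eq:Jh} together with $\zeta_n\to\zeta$. For each fixed large $r$ and each $D$, with probability at least $1-C_Dr^{-D}-o(1)$ as $n\to\infty$,
\begin{equation}\label{eq:rigid}
|h_k(u)+pk-u|\le Cr^{2\epsilon}\quad(|k|,|u|\le\kappa r),\qquad|\log m_{h(0)}(\ii r)-\log\zeta|\le2r^{\epsilon-1}.
\end{equation}
The same holds around $x_n+x$ for each fixed $x$, with the same constants, because these boxes satisfy the same hypotheses as $x_n$.

\emph{Passage to the limit.} By \eqref{eq:rigid} the arrays are tight. So are the paths at the times $T(x_n+x)$ and their Kerov functions. Take a joint limit point. Summing the failure probabilities in \eqref{eq:rigid} over dyadic $r$ gives (R). It also shows that each limiting path lies in $\cH$ and that its limiting Kerov function is \eqref{eq:mh}. By the strong Markov property and Lemma \ref{lem:dynamics}(ii), the evolution after $T(x)$ is the growth process on $\cH$ started from the limiting path. Boxes not covered by that path are added strictly after $T(x)$, so the path equals $h(T(x))$. This is (M).
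\end{proof}

\section{Uniqueness of the Local Limit}\label{sec:uniqueness}

In this section we prove Proposition \ref{prop:uniqueness}. Throughout, $h$ is a local limit, and constants may also depend on the moment bounds in (R). Moving the origin to another box gives a local limit with the same bounds.

We call a path $g$ \emph{$A$-regular at $k$} if $|g_{k+l}-g_k+pl|\le A(1+|l|)^{1/10}$ for all $l$. Up to translation these paths form a compact subset of $\cH$. Hence their corners within distance $W$ of $k$ have rates at least $\kappa_{A,W}$, and the straight segments through the vertex $k$ have length at most $C_A$.

\begin{lemma}\label{lem:regular}
For $A,L\ge1$, the set of $(k,t)$ with $|k|,|t|\le L$ such that $h(t)$ is not $A$-regular at $k$ has expected measure at most $CL^2(A^{-1}+L^{-1})$.
\end{lemma}

\begin{proof}
By (R) with $l=0$, a box $x$ remains the last covered box on its diagonal $k$ for a time of at most $C\Xi_x^2$. During this time the path is $C\Xi_x^2$-regular at $k$, again by (R). Unless $\Xi_0>\sqrt L$, only boxes with $|x|\le CL$ occur in the given range. Now sum $\E[C\Xi_x^2;\,C\Xi_x^2>A]\le C/A$ over these boxes.
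\end{proof}

Fix a measurable function $\phi$ of $(T(y)-T(0))_{|y|_\infty\le y_0}$ with $|\phi|\le1$, and let $\phi_x$ be the same function of the increments around $x$. For $g\in\cH$ and an integer $r>g_0+y_0$, let $\Phi_r(g)$ be the expectation of $\phi_{(r,r)}$ for the growth process started from $g$. For smaller $r$ put $\Phi_r(g)=0$. By Lemma \ref{lem:dynamics}(ii), $\Phi_r$ is continuous on $\cH$.

\subsection{Coupling of Neighbouring Paths}

The following lemma is the main step.

\begin{lemma}\label{lem:neighbour}
For each $s\ge0$,
\[
\lim_{r\to\infty}\E\sup\big\{|\Phi_r(g)-\Phi_r(h(s))|\;:\;h(s)-1\le g\le h(s)\big\}=0,
\]
uniformly over local limits with given moment bounds in \emph{(R)}.
\end{lemma}

\begin{proof}
The supremum is over a compact set, so we can choose a maximizer $g$ as a measurable function of $h(s)$. We move the origin to the target box $(r,r)$; both paths then start at time $T(-r,-r)+s$. Fix large integers $j_0$ and $K$, and put
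\[
N=\lfloor\log_2r\rfloor-1,\qquad a=N^{-3/4},\qquad\tau_j=T(-2^j,-2^j).
\]
Measured from the start, the $\tau_j$ are stopping times.

\emph{The stages.} For $N\ge j>j_0$, stage $j$ is the time interval $[\tau_j,\tau_{j-1})$. During it we use the spectral parameter
\[
z(t)=\theta\zeta\,\big(2^j-(t-\tau_j)\big).
\]
The last stage is $[\tau_{j_0},\tau_{j_0}+2^{j_0+1}]$, with the constant parameter $z(t)=\theta\zeta2^{j_0}$. We \emph{abort} if $\tau_N$ precedes the start, as soon as $|m_{h(t)}(z(t))-\zeta|>2^{-j/2}$ in stage $j$, and as soon as the length of a stage $j>j_0$ is seen to differ from $2^{j-1}$ by more than $2^{j/2}$. Let $j_0$ and $r$ be large. By (R) and \eqref{eq:mh}, on the event $\{\Xi_0\le2^{j_0/4}\}$ we never abort, and all boxes on which $\phi$ depends are added by $h$ during the last stage.

\emph{The acceleration.} We drive $h$ by $\mathcal N$, and $g$ by $\mathcal N$ together with finitely many extra points. Write $d=h-g$. In a stage $j>j_0$, until we abort, extra points $(k,t,u)$ appear with the predictable intensity $a2^{-j}$ on the set
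\[
|k|\le K2^j,\qquad u\le1,\qquad d_k(t-)=1 .
\]
The relation $h-1\le g\le h$ is preserved between extra points by Lemma \ref{lem:dynamics}(i), and at extra points by construction.

The noise driving $g$ has intensity $1+a2^{-j}$ on a set of measure at most $CK4^j$ in stage $j$, and intensity one elsewhere. We use Girsanov's theorem for point processes \cite[Chapter III]{JS} and the inequality $(1+y)\log(1+y)-y\le y^2$. Given the initial paths, the law of this noise has relative entropy at most
\begin{equation}\label{eq:entropy}
CKa^2N=CKN^{-1/2}
\end{equation}
with respect to the Poisson law. By Pinsker's inequality, the law of $g(\cdot)$ is within $o(1)$ in total variation of that of the unperturbed process. It remains to show that $g$ catches up with $h$.

\emph{A supermartingale.} Let $Y(t)=U_{g(t),h(t)}(z(t))$ until we abort, and $Y(t)=0$ afterwards. Since $0\le d\le1$, we have $Y\le C$. In a stage $j>j_0$ the imaginary part of $z$ is comparable to $2^j$. By \eqref{eq:flux} and \eqref{eq:Uf}, the growth of the two paths and the motion of $z$ contribute the drift
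\[
\big\langle\Im\big[m_h(1-e^{-f})\big]\big\rangle(z)-\Im\big[\zeta f(z)\big]=\cO(2^{-3j/2}\,Y).
\]
Here we used $m_h=\zeta+\cO(2^{-j/2})$, $f=\cO(2^{-j}Y)$ and $f'=\cO(4^{-j}Y)$. Since $P_k(z)\ge\kappa_K2^{-j}$ for $|k|\le K2^j$, the extra points contribute a drift of at most $-\kappa_Ka\,\gamma(t)$, where
\[
\gamma(t)=4^{-j}\sum_{|k|\le K2^j}d_k\min\{\mu_k(g),1\}
\]
until we abort, and $\gamma=0$ afterwards. At the end of the stage $z$ jumps by $\cO(2^{j/2})$. By Harnack's inequality this multiplies $Y$ by at most $1+C2^{-j/2}$. In the last stage the drift is at most $C2^{-j_0}Y$, by \eqref{eq:crude}.

All the multiplicative errors together amount to a factor of at most $C\prod_j(1+C2^{-j/2})\le C$. After discounting by them, $Y$ is a bounded nonnegative supermartingale. Optional stopping gives
\begin{equation}\label{eq:super}
\E\,Y(\sigma')\le C\,\E\,Y(\sigma)\quad\text{for stopping times }\sigma\le\sigma',\qquad\sum_{j_0<j\le N}G_j\le\frac{C_K}a,
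\end{equation}
where $G_j$ is the expected integral of $\gamma$ over stage $j$. Hence there is a deterministic $j\in[N/2,N]$ with $G_j\le C_KN^{-1/4}$.

\emph{The discrepancy is small.} Suppose that $d_k=1$. If the edge of $g$ entering $k$ is horizontal, then $d_{k-1}=1$. If the edge leaving $k$ is vertical, then $d_{k+1}=1$. If neither holds, $k$ is a corner of $g$. Following a straight segment, we thus reach a corner $l$ of $g$ with $d_l=1$. If $h$ is $A$-regular at $k$, then $g$ is $(A+1)$-regular there, so $|l-k|\le C_A$ and $\mu_l(g)\ge\kappa_A$.

In the chosen stage we have $Y\le C2^{-j}\sum_{|k|\le K2^{j-1}}d_k+C/K$. The stage is contained in $[-2^{j+1},0]$ with probability $1-o(1)$, so Lemma \ref{lem:regular} controls the points that are not regular. Therefore
\[
2^{-j}\int_0^{2^{j-2}}\E\,Y(\tau_j+t)\diff t\le C_AG_j+\frac{C_K}A+\frac CK+o(1).
\]
We let $r\to\infty$ and then $A\to\infty$, and use the first bound in \eqref{eq:super}. It follows that $\E\,Y(\sigma')\le C/K+o(1)$ for every stopping time $\sigma'$ in the last stage.

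Take for $\sigma'$ the first time in that stage at which a box $y$ with $|y|_\infty\le y_0$ lies between $g$ and $h$, or the end of the stage if there is no such time. In the first case $Y(\sigma')\ge\kappa2^{-j_0}$, unless we have aborted. So the two processes add all these boxes at the same times, except with probability
\[
\P(\Xi_0>2^{j_0/4})+C2^{j_0}/K+o(1).
\]
Together with \eqref{eq:entropy}, this proves the lemma when we let $r$, then $K$, and then $j_0$ tend to infinity.
\end{proof}

\begin{lemma}\label{lem:stationary}
Every local limit has stationary increments.
\end{lemma}

\begin{proof}
Let $e=(1,0)$ or $e=(0,1)$. The translate of a path $h$ by $-e$ is $h_{k-1}-1$ or $h_{k+1}$, respectively, so it lies between $h-1$ and $h$. The process started from the translate is, in law, the translate of the process. We apply Lemma \ref{lem:neighbour} with $s=0$ and with the origin moved to $(-r,-r)$. It bounds $|\E\phi_e-\E\phi_0|$ by a quantity that tends to zero as $r\to\infty$.
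\end{proof}

\subsection{Removal of Crossings}

Let $h$ and $h'$ be two local limits. By (M) we may construct them for $t\ge0$ from independent initial paths and the same noise $\mathcal N$. Put $d=h'-h$. We write $\Av$ for the expectation combined with the average over $|k|\le L$ and $0\le t\le L$.

\begin{lemma}\label{lem:crossing}
For fixed $W$ we have $\Av\mathbf 1\{d(t)\text{ takes more than two values on }[k-W,k+W]\}\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the first time at which $|h_k(t)+pk-t|$ or $|h'_k(t)+pk-t|$ exceeds $L^{1/10}(L+|k|)^{1/10}$ for some $k$. By (R), $\P(\sigma\le L)\to0$. Before $\sigma\wedge L$ we have $|d_k|\le CL^{1/5}$ for $|k|\le2L$.

Fix an integer $|j|\le CL^{1/5}$ and consider the path $g=\max(h,h'-j)\in\cH$. Its height $g_k$ increases with rate $\mu_k(h)$ if $d_k<j$, with rate $\mu_k(h')$ if $d_k>j$, and with rate $\max\{\mu_k(h),\mu_k(h')\}$ if $d_k=j$. By \eqref{eq:mono} this rate equals $\mu_k(g)-D_{k,j}$ for some $D_{k,j}\ge0$. Thus $U=U_{h,g}(\ii L)$ has the drift
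\[
\langle\Im(m_g-m_h)\rangle(\ii L)-\sum_kD_{k,j}P_k(\ii L),
\]
where $P_k$ refers to $g$. Before $\sigma\wedge L$ we have $U\le CL^{1/5}$, the first term is $\cO(L^{-4/5})$ by \eqref{eq:crude}, and $P_k(\ii L)\ge\kappa/L$ for $|k|\le2L$. Using $U\ge0$ and summing over $j$, we obtain
\begin{equation}\label{eq:dissipation}
\E\int_0^{\sigma\wedge L}\sum_{|j|\le CL^{1/5}}\sum_{|k|\le2L}D_{k,j}\diff t\le CL^{7/5}.
\end{equation}

Suppose that $d$ takes three values on $[k-W,k+W]$. Neighbouring values of $d$ differ by at most one. So there are $j$ and $k_1\le k_2$ in the window such that $d=j$ on $[k_1,k_2]$ and $\{d_{k_1-1},d_{k_2+1}\}=\{j-1,j+1\}$. The corresponding path $g$ enters $k_1$ vertically and leaves $k_2$ horizontally, so it has a corner $l\in[k_1,k_2]$. Each of $h$ and $h'-j$ agrees with $g$ at $l$, and lies strictly below $g$ at $k_1-1$ or at $k_2+1$. The second bound in \eqref{eq:mono} therefore gives
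\[
D_{l,j}\ge\kappa W^{-2}\mu_l(g).
\]
If $h$ and $h'$ are both $A$-regular at $k$, the right hand side is at least $\kappa_{A,W}$. By \eqref{eq:dissipation} and Lemma \ref{lem:regular}, the average in the statement is at most $C_{A,W}L^{-3/5}+C/A+o(1)$, and $A$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniqueness}]
In view of Lemma \ref{lem:stationary}, it remains to show that $\phi$ has the same expectation for $h$ and $h'$. For an integer $M\ge y_0$ define
\[
\Psi(g)=\frac1M\sum_{r=M+1}^{2M}\Phi_{g_0+r}(g),\qquad\omega(h)=\sup_{h-1\le g\le h}|\Psi(g)-\Psi(h)| .
\]
The function $\Psi$ is continuous on $\cH$ and satisfies $\Psi(g+1)=\Psi(g)$. Under $\Av$ we evaluate these functions on the paths at time $t$, translated so that diagonal $k$ becomes diagonal $0$.

First we compute $\Av\Psi(h)$. By the Markov property, the integral over $t\le L$ on diagonal $k$ is the expectation of a weighted sum of the variables $\phi_{x_i}$, where $x_i=(i,i+k)$. The weight of $x_i$ is
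\[
M^{-1}\big|\{0\le t\le L:\ i-2M\le h_k(t)<i-M\}\big|,
\]
and the weights sum to $L$. By (R), with probability $1-o(1)$ the weight equals $[T(x_{i-M})-T(x_{i-2M})]/M$ for all $i$ with $\sqrt L\le i+pk\le L-\sqrt L$. This quotient is $1+\cO(M^{-1/2})$ in mean, again by (R). Since $\E\phi_{x_i}=\E\phi$ by Lemma \ref{lem:stationary},
\begin{equation}\label{eq:av1}
\limsup_{L\to\infty}\big|\Av\Psi(h)-\E\phi\big|\le CM^{-1/2}.
\end{equation}
The same holds for $h'$.

Next we split the time integral according to the last covered box on diagonal $k$. Stationarity gives
\begin{equation}\label{eq:av2}
\limsup_{L\to\infty}\Av\omega(h)\le C\,\E\int_0^{T(1,1)}\omega(h(s))\diff s .
\end{equation}
In this integral $h_0(s)=0$, and replacing $g_0$ by $0$ in the definition of $\Psi(g)$ costs at most $2/M$. Since $\E\,T(1,1)<\infty$, Lemma \ref{lem:neighbour} and dominated convergence show that the right hand side of \eqref{eq:av2} tends to zero as $M\to\infty$.

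Finally, suppose that both paths are $A$-regular at $k$ and that $d$ takes at most two values on $[k-W,k+W]$. Choose $j$ with $h-1\le h'-j\le h$ on this window, and let $g$ be the pointwise median of $h-1$, $h'-j$ and $h$. Then $h-1\le g\le h$, and $g=h'-j$ on the window. After translation, $g$ and $h'-j$ lie in a compact subset of $\cH$ that depends only on $A$, and their distance is at most $C_AW^{-9/10}$. Hence
\[
|\Psi(h')-\Psi(h)|\le\omega(h)+\varepsilon(W),
\]
where $\varepsilon(W)\to0$ as $W\to\infty$ for fixed $A$ and $M$. We average this inequality, use Lemmas \ref{lem:regular} and \ref{lem:crossing} for the excluded points, and let $L$, $W$, $A$, $M$ tend to infinity in this order. By \eqref{eq:av1} and \eqref{eq:av2}, the two expectations of $\phi$ agree.
\end{proof}

\section{Application to Young Tableaux}\label{sec:tableaux}

To apply Theorem \ref{thm:main}, we need to locate the path on the scale $R$.

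\begin{lemma}\label{lem:lln}
In the setting of Theorem \ref{thm:main}, for $0\le u\le t$ the function $m_{uR}(Rz)$ converges in probability to a deterministic analytic function $\fm_u$ on $\C_+$, which is determined by
\begin{equation}\label{eq:burgers}
\fm_u\Big(w'-\theta\,\fm(w')\int_0^ue^{-\theta bu'}\diff u'\Big)=e^{-\theta bu}\,\fm(w')
\end{equation}
whenever the argument lies in $\C_+$. Moreover, $(J_{tR}-J_0)(Rc)/R$ converges in probability, locally uniformly in $c$, to a deterministic function.
\end{lemma}

\begin{proof}
We saw in the proof of Proposition \ref{prop:existence} that the argument in \eqref{eq:burgers}, at $u=t$, is an open map near $w$. So there is an open set of $w'$ for which the argument stays in $\C_+$ up to time $t$. There Lemma \ref{lem:char}(i) gives \eqref{eq:burgers}, uniformly in $u$. By \eqref{eq:lip} and Vitali's theorem, the convergence extends to compact subsets of $\C_+$. Now \eqref{eq:flux} gives
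\begin{equation}\label{eq:swept}
\frac1R\,U_{h(0),h(tR)}(Rz)\to\int_0^t\big(\Im\fm_u(z)-b\eta\big)\diff u ,
\end{equation}
because the martingale part of $U$ has predictable variation $\cO(1)$ with high probability. Up to a constant factor, the left hand side is the Poisson integral of $(J_{tR}-J_0)(R\,\cdot\,)/R$. These functions are nonnegative and uniformly Lipschitz, so they converge locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tableau} and of the symmetry in Theorem \ref{thm:main}]
Rotate the plane by $180^\circ$. The boundary of $\lambda_n$ becomes a path with Kerov function $m(z)=-F_{\lambda_n}(-z)/R$, for which $B=1/R$ and the rates are $\nu_k/R$. This form of $m$ is preserved by \eqref{eq:update}. The growth process therefore removes the boxes of $\lambda_n$ in the order $n,n-1,\dots$ of a $\theta$-random tableau.

The number of remaining boxes is a death process with rate $\theta/R$ per box. At a time $(t+o(1))R$ it is $(q+o(1))n$ with $q=e^{-\theta t}$, and over a bounded interval of length $s$ at such a time it decreases by $(qs+o(1))R$. Both estimates hold uniformly in probability, by concentration of binomial variables.

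We use Theorem \ref{thm:main} with $b=1$ and $\fm(z)=-F(-z)$, at the point $-\bar w$. Then \eqref{eq:liquid} yields the stated value of $q$, the content $-E$, and $v\zeta_p=-q\overline{F(w)}$. This gives the stated $p$, and $v=\ell q\Im F(w)/\pi$, so that $qR/v=\delta_n$. The rescaled boundaries of $\lambda_n$ converge, since their slopes converge weakly and $J(c)\le Cn/|c|$ for $c<0$. By Lemma \ref{lem:lln}, the rescaled boundaries at time $tR$ converge as well. Changing $o(n)$ boxes does not affect the limit. This proves Theorem \ref{thm:tableau}, with $-\cT_{\theta,p}(-\,\cdot\,)$ in place of $\cT_{\theta,p}$.

It remains to prove the symmetry. Start the growth process from the empty diagram, with $m=-R/z$ and $R=\sqrt{\theta n}$, and run it until time $R/\theta$. Boxes are added with total rate $R$. For $0<q\le1$, \eqref{eq:burgers} shows that $\fm_{q/\theta}=-1/F_q$, where $F_q+q/F_q=z$. Given the final diagram, the order of the boxes is a $\theta$-random tableau, and the result just proved applies to it with $F=F_1$.

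For $q<1$ and $|E|<2\sqrt q$, consider boxes at the point of content $E$ of the limiting curve at time $q/\theta$. The tableau result applies to them with $w=F_q(E)/q+q/F_q(E)$, for which $F(w)=F_q(E)/q$. Theorem \ref{thm:main} applies to them directly, at the point $F_q(E)$. Both give the same $p$, and the same scale $\delta_n$ because $|F_q(E)|^2=q$. The two limits are $-\cT_{\theta,p}(-\,\cdot\,)$ and $\cT_{\theta,p}$, so these have the same law. As $E$ varies, $p$ takes every value in $(0,1)$.
\end{proof}

\begin{remark}\label{rem:full}
In Theorem \ref{thm:tableau} we have $\Im F(w)\le\Im w+1/\Im w$. By \eqref{eq:burgers}, $\Im\fm_u$ is therefore bounded near the real axis, locally uniformly in $u>0$. So \eqref{eq:swept} shows that the limiting curve moves with the speed $\theta\Im\fm_u(c+\ii0)/\pi$ for almost every $(c,u)$. Where this speed is positive, \eqref{eq:liquid} has a solution in $\C_+$, and the other pairs $(c,u)$ sweep out no area. Thus almost every point of the limit shape is liquid.
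\end{remark}

\appendix
\section{Comparison to Random Matrix Minors}\label{sec:minors}

We return to the analogy with interlacing eigenvalues. Let $H$ be uniformly distributed on the set of $N\times N$ complex Hermitian matrices with $0\le H\le1$. For $1\le i\le j\le N$, let $\Lambda(i,j)$ be the $i$-th smallest eigenvalue of the upper left minor of size $N-(j-i)$.

\begin{theorem}\label{thm:minors}
For every $0<p<1$ there are labels $x_N$ in the bulk and a constant $a>0$ such that
\[
\big(aN\,[\Lambda(x_N+x)-\Lambda(x_N)]\big)_{x\in\Z^2}\Rightarrow\cT_{1,p}.
\]
Moreover, $\cT_{1,p}(1,1)$ has the Gaudin--Mehta distribution, that is, the spacing distribution of the sine process of unit density. In particular, for uniform tableaux in the setting of Theorem \ref{thm:tableau}, this is the limit law of $[\mathsf T(x_n+(1,1))-\mathsf T(x_n)]/\delta_n$.
\end{theorem}

\begin{proof}
We use the classical description of minors by Gelfand--Tsetlin patterns \cite{Bar}. Given the spectrum of $H$, the array $\Lambda$ is uniform among the interlacing arrays with this main diagonal, and the volume of that set is proportional to the Vandermonde determinant. The spectrum of $H$ has density proportional to the squared Vandermonde determinant on $[0,1]^N$. It follows that $\Lambda$ is the upper half of a uniformly random increasing filling of the $N\times N$ square by numbers in $[0,1]$. Such a filling arises from a uniform tableau when the entry $l$ is replaced by the $l$-th smallest of $N^2$ independent uniform variables.

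We may therefore apply Theorem \ref{thm:tableau} with $F(w)=w-1/w$. Here
\[
E=\frac{2\Re w}{1+|w|^2},\qquad\cot\pi p=\frac{|w|^2-1}{|w|^2+1}\,\cot\arg w .
\]
So every $p$ occurs at a point with $E>0$, which lies strictly above the main diagonal. This proves the first claim.

The entries of $\Lambda$ on diagonal $k$ form the Jacobi unitary ensemble with weight $y^k(1-y)^k$. Its correlation kernel converges to the sine kernel, locally uniformly in the bulk \cite{Col}. By the standard passage from kernels to spacings \cite{Dei}, the law of a normalized gap, averaged over a window of $L$ labels with $L/N\to0$ sufficiently slowly, tends to the Gaudin--Mehta law. Theorem \ref{thm:tableau} gives the same limit $\cT_{1,p}(1,1)$ for every sequence of labels in this window. Both limits have mean one, so they coincide.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agg} A.~Aggarwal. Universality for lozenge tiling local statistics. \emph{Ann. of Math.} 198, 2023.

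\bibitem{Ass} T.~Assiotis. Uniqueness for DLR equations of $\mathsf{Sine}_\beta$. arXiv:2609.06832.

\bibitem{Bar} Yu.~Baryshnikov. GUEs and queues. \emph{Probab. Theory Related Fields} 119, 2001.

\bibitem{Bia} P.~Biane. Representations of symmetric groups and free probability. \emph{Adv. Math.} 138, 1998.

\bibitem{BBFM} J.~Borga, C.~Boutillier, V.~F\'eray, and P.-L.~M\'eliot. A determinantal point process approach to scaling and local limits of random Young tableaux. \emph{Ann. Probab.} 53, 2025.

\bibitem{BH} P.~Bourgade and J.~Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

\bibitem{Bou} C.~Boutillier. The bead model and limit behaviors of dimer models. \emph{Ann. Probab.} 37, 2009.

\bibitem{Col} B.~Collins. Product of random projections, Jacobi ensembles and universality problems arising from free probability. \emph{Probab. Theory Related Fields} 133, 2005.

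\bibitem{Dei} P.~Deift. \emph{Orthogonal Polynomials and Random Matrices: A Riemann--Hilbert Approach}. Courant Lecture Notes 3, 1999.

\bibitem{DF} M.~Do{\l}\c{e}ga and V.~F\'eray. Gaussian fluctuations of Young diagrams and structure constants of Jack characters. \emph{Duke Math. J.} 165, 2016.

\bibitem{ES} L.~Erd\H{o}s and D.~Schr\"oder. Fluctuations of rectangular Young diagrams of interlacing Wigner eigenvalues. \emph{Int. Math. Res. Not.}, 2018. arXiv:1608.05163.

\bibitem{FFN} B.~Fleming, P.~Forrester, and E.~Nordenstam. A finitization of the bead process. \emph{Probab. Theory Related Fields} 152, 2012.

\bibitem{GP} V.~Gorin and L.~Petrov. Universality of local statistics for noncolliding random walks. \emph{Ann. Probab.} 47, 2019.

\bibitem{GR} V.~Gorin and M.~Rahman. Random sorting networks: local statistics via random matrix laws. \emph{Probab. Theory Related Fields} 175, 2019.

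\bibitem{GS} V.~Gorin and M.~Shkolnikov. Multilevel Dyson Brownian motions via Jack polynomials. \emph{Probab. Theory Related Fields} 163, 2015.

\bibitem{GH} A.~Guionnet and J.~Huang. Rigidity and edge universality of discrete $\beta$-ensembles. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{HuaWalks} J.~Huang. $\beta$-nonintersecting Poisson random walks: law of large numbers and central limit theorems. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{HuaMinors} J.~Huang. Eigenvalues for the minors of Wigner matrices. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58, 2022.

\bibitem{HL} J.~Huang and B.~Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} 175, 2019.

\bibitem{JS} J.~Jacod and A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Springer, second edition, 2003.

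\bibitem{Ker93} S.~V.~Kerov. Transition probabilities for continual Young diagrams and the Markov moment problem. \emph{Funct. Anal. Appl.} 27, 1993.

\bibitem{Ker00} S.~V.~Kerov. Anisotropic Young diagrams and Jack symmetric functions. \emph{Funct. Anal. Appl.} 34, 2000.

\bibitem{LSY} B.~Landon, P.~Sosoe, and H.-T.~Yau. Fixed energy universality of Dyson Brownian motion. \emph{Adv. Math.} 346, 2019.

\bibitem{Lig} T.~M.~Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4, 1976.

\bibitem{Mou} T.~S.~Mountford. A coupling of infinite particle systems. \emph{J. Math. Kyoto Univ.} 35, 1995.

\bibitem{PR} B.~Pittel and D.~Romik. Limit shapes for random square Young tableaux. \emph{Adv. in Appl. Math.} 38, 2007.

\bibitem{Ple} \AA.~Pleijel. On a theorem by P.~Malliavin. \emph{Israel J. Math.} 1, 1963.

\bibitem{RV} A.~F.~Ram\'irez and S.~R.~S.~Varadhan. Relative entropy and mixing properties of interacting particle systems. \emph{J. Math. Kyoto Univ.} 36, 1996.

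\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140, 1991.

\bibitem{Sun} W.~Sun. Dimer model, bead and standard Young tableaux: finite cases and limit shapes. Preprint, 2018.

\bibitem{Tao} T.~Tao. On the distribution of eigenvalues of GUE and its minors at fixed index. Preprint, 2024.

\bibitem{vdG} S.~van de Geer. Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes. \emph{Ann. Statist.} 23, 1995.

\bibitem{vSW} P.~von Soosten and S.~Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24, 2019.

\bibitem{Xu} J.~Xu. Airy limit for the Jack process and topological expansion. arXiv:2609.03532.

\end{thebibliography}

\end{document}
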